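\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\frk}{\operatorname{flat-rk}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}

\title{Non-discrete automorphism groups of Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a thick, locally finite building of type $\widetilde A_2$, $\widetilde C_2$ or $\widetilde G_2$, and let $G$ be a closed, cocompact group of type-preserving automorphisms of $X$. We prove that either $G$ is discrete, or $G$ fixes a vertex at infinity, or $X$ is a Bruhat--Tits building and $G$ contains its root groups. The second case does not occur if $G$ is unimodular. In particular, an exotic building with a uniform lattice has a discrete automorphism group, which answers a question of Steger. It follows that such lattices are quasi-isometrically rigid. It also follows that a unimodular $G$ is either discrete or of flat rank $2$.

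\medskip
\noindent\textbf{Keywords:} totally disconnected group, flat rank, exotic building, Moufang property, projectivity, quasi-isometric rigidity.

\noindent\textbf{Mathematics Subject Classification:} 20E42, 22D05, 51E24, 20F65.
\end{abstract}

\section*{Introduction}

The structure theory of totally disconnected, locally compact groups, which began with the scale function and tidy subgroups \cite{W94,W04}, provides these groups with analogues of split tori and of rank; see \cite{CW,W25} for recent accounts. Baumgartner, R\'emy and Willis \cite{BRW} compared the resulting invariant, the \textbf{flat rank}, with the geometry of buildings. Their method applies to groups which are transitive on the pairs of chambers at each Weyl distance. The conjecture on Coxeter groups which they left open was proved by Caprace and Haglund \cite{CH}.

One motivation of \cite{BRW} was to find out how far compactly generated simple groups can differ from algebraic groups over local fields, and whether they might be classified. It is now known that they fall into uncountably many isomorphism classes \cite{Smith}, and even into uncountably many local isomorphism classes \cite{Cas}. One may still hope that geometry of higher rank forces a non-discrete group to be algebraic. In this paper we prove this for irreducible Euclidean buildings, with no transitivity assumption.

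A thick irreducible Euclidean building of dimension at least $2$ is a \textbf{Bruhat--Tits building} if its building at infinity is Moufang. The locally finite ones are the buildings of simple algebraic groups over non-archimedean local fields \cite[Chapter~28]{Weiss}. All other buildings are called \textbf{exotic}. By a theorem of Tits \cite{Tits}, exotic buildings have dimension $2$. In that dimension they abound, and a number of them admit uniform lattices \cite{CMSZ,Radu,TW}. Steger asked whether an exotic $\widetilde A_2$-building with a uniform lattice can have a non-discrete automorphism group; see \cite{Radu}. Our main result settles this question for all three types.

\begin{thmA}
Let $X$ be a thick, locally finite, irreducible Euclidean building of dimension $2$. Let $G$ be a closed group of type-preserving automorphisms which acts cocompactly on $X$. Then exactly one of the following holds.
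\begin{itemize}
\item[\rm(i)] $G$ is discrete.
\item[\rm(ii)] $G$ fixes a vertex of the building at infinity, and is not unimodular.
\item[\rm(iii)] $X$ is a Bruhat--Tits building and $G$ contains all its root groups.
\end{itemize}
\end{thmA}

Case (ii) is illustrated by parabolic subgroups. It also occurs for exotic buildings, as examples of Van Maldeghem show \cite{VM90}. The theorem fails for trees and for products of trees.

The earlier results known to us need transitivity. Strongly transitive actions were treated by Van Maldeghem and Van Steen \cite{VMVS} in type $\widetilde A_2$, and by Caprace and Monod \cite{CM} in general. The closest result is due to Radu \cite{Radu}. He proved that an $\widetilde A_2$-building with a non-discrete automorphism group is Bruhat--Tits if that group is transitive on the panels of each type, and also in certain vertex-transitive cases.

The proof of Theorem~A has four steps. Suppose that $G$ fixes no vertex at infinity. First, walls which are axes of elements of $G$ are dense (Proposition~\ref{prop:periodic}). Second, we consider the group $E(\xi)$ induced on the panel tree of a vertex $\xi$ at infinity by fixators of rays. For generic $\xi$ it is normalized by all projectivities (Theorem~\ref{thm:invariance}, the Invariance Theorem). Since the projectivity group is doubly transitive, $E(\xi)$ is trivial or transitive on the ends of the tree. Third, if $G$ is not discrete, then these generic groups are not all trivial (Theorem~\ref{thm:nontrivial}). A limit of conjugates of small elements would only give information about special vertices. We show instead that the fixed set of a small element ends along a long wall segment in an open set of directions, of size independent of the element. Fourth, transitivity on residues at infinity yields the Moufang property.

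The idea of combining projectivities with the flow along singular lines comes from Bader, Caprace and L\'ecureux \cite{BCL}, who used it to prove that exotic $\widetilde A_2$-lattices are not linear. The final passage from chamber-transitivity at infinity to the Moufang property is in substance contained in \cite{CM}; we include a short proof.

The first application concerns the flat rank and the classification question.

\begin{thmB}
Let $X$ and $G$ be as in Theorem~A, and suppose that $G$ is unimodular and not discrete. Then $\frk(G)=2$. If $G$ is moreover topologically simple, then $G\cong\mathbf G(k)^+/Z$, where $\mathbf G$ is a simple algebraic group of $k$-rank $2$ over a non-archimedean local field $k$ and $Z$ is the center of $\mathbf G(k)^+$.
\end{thmB}

The second application concerns discrete groups.

\begin{thmC}
Let $X$ be a locally finite exotic building and let $\Gamma$ be a uniform lattice in $\Aut(X)$. Then $\Aut(X)$ is discrete and contains $\Gamma$ with finite index. Every finitely generated group quasi-isometric to $\Gamma$ maps with finite kernel onto a subgroup of finite index in $\Aut(X)$.
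\end{thmC}

Thus the quasi-isometry class of an exotic lattice is a single commensurability class, up to finite kernels.

We do not settle whether a non-discrete, compactly generated, topologically simple, totally disconnected group can have flat rank $0$. Theorem~B only excludes this for groups acting on the buildings considered here. Our proof also uses cocompactness, which we expect to be unnecessary.

\begin{conj}
If the automorphism group of a locally finite exotic building contains a discrete subgroup $\Gamma$ with $\sum_{v\in\Gamma\backslash X^{(0)}}|\Gamma_v|^{-1}<\infty$, then it is discrete.
\end{conj}

\textsc{Organization of the paper.} Section~\ref{sec:prelim} collects facts on sectors, panel trees and projectivities. Density of periodic walls is proved in Section~\ref{sec:periodic}, and Theorem~A in Section~\ref{sec:main}. Theorems~B and~C are deduced in Section~\ref{sec:appl}.

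\section{Euclidean buildings and their geometry at infinity}\label{sec:prelim}

The standard facts recalled here can be found in \cite{AB,KL,Par,Weiss}.

\subsection{Charts and sectors}

Let $\A$ be the Euclidean plane, tessellated by an irreducible affine Weyl group $W$, with a special vertex as origin. The stabilizer $W_0$ of the origin is dihedral of order $2n$, where $n\in\{3,4,6\}$. We fix a closed Weyl sector $Q_0$ with tip $0$; its angle is $\pi/n$.

Throughout, $X$ is a thick, locally finite building of type $W$, with its $\mathrm{CAT}(0)$ metric and its complete system of apartments. Its triangles are called \textbf{alcoves}. A \textbf{chart} is a type-preserving isomorphism of $\A$ onto an apartment, and a \textbf{wall} of $X$ is the image of a wall of $\A$ under a chart. A geodesic which contains an edge lies in a wall. The group $\Aut(X)$ carries the permutation topology, in which vertex stabilizers are compact and open. \emph{Until the end of Section~\ref{sec:main}, $G$ is a closed, cocompact, type-preserving subgroup of $\Aut(X)$.}

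The building at infinity $\Delta$ is a generalized $n$-gon: a bipartite graph of diameter $n$ and girth $2n$. We write $d$ for its graph distance. Its vertices are called \textbf{ideal vertices}, and its edges \textbf{chambers}. The set of chambers is $\Ch$, and $\Res(\xi)$ is the set of chambers containing $\xi$. The sector with tip $p$ which represents the chamber $C$ is denoted $Q(p,C)$. If $p$ is special, its \textbf{germ} is its alcove at $p$. Two sectors, or two rays, with tip $p$ \textbf{agree to depth $k$} if they have the same intersection with the closed ball of radius $k$ about $p$.

Declaring chambers to be close when their sectors at $p$ agree to a large depth makes $\Ch$ a compact metrizable space. The ideal vertices of each type are topologized in the same way, using rays. These topologies do not depend on $p$.

We use two facts about apartments. An alcove and a chamber always lie in a common apartment. So do two sectors with the same special tip whose germs are opposite in the link of that tip.

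\begin{lemma}\label{lem:glue}
Let $\iota$ be a chart, $y$ a special vertex of $\A$, and $Q$ a sector with the same tip and germ as $\iota(y+Q_0)$. There is a chart $\iota'$ which coincides with $\iota$ on $y-Q_0$ and maps $y+Q_0$ onto $Q$. If $y\in Q_0$ and $Q$ agrees with $\iota(y+Q_0)$ to depth $k$, then $\iota'(Q_0)$ agrees with $\iota(Q_0)$ to depth $k$.
\end{lemma}

\begin{proof}
The sectors $Q$ and $\iota(y-Q_0)$ have opposite germs, which gives $\iota'$. The set on which $\iota$ and $\iota'$ coincide is closed and convex, and contains $y-Q_0$. It is therefore stable under translation by every vector of $-Q_0$, in particular by $-y$ if $y\in Q_0$.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $\iota$ be a chart, $B\subset\A$ a bounded set, and $\sigma^+,\sigma^-$ opposite simplices of $\partial\A$. If $s^\pm$ are simplices of $\Delta$ sufficiently close to $\iota(\sigma^\pm)$, then some chart $\iota'$ coincides with $\iota$ on $B$ and satisfies $\iota'(\sigma^\pm)=s^\pm$.
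\end{lemma}

\begin{proof}
We may assume that $\sigma^+$ lies in the boundary at infinity of $Q_0$. Choose special vertices $y^\pm$ with $B\subset(y^+-Q_0)\cap(y^-+Q_0)$. If $s^+$ is close to $\iota(\sigma^+)$, it is a face of a chamber whose sector at $\iota(y^+)$ has the same germ as $\iota(y^++Q_0)$. This is clear if $s^+$ is a chamber; if it is a vertex, use an apartment containing $s^+$ and that germ. Apply Lemma~\ref{lem:glue} at $y^+$. This leaves the chart unchanged on $y^--Q_0$, and we repeat the operation at $y^-$ in the opposite direction.
\end{proof}

In particular, opposition is an open relation. Moreover, if $\xi_j\to\xi$, then every chamber of $\Res(\xi)$ is a limit of chambers $C_j\in\Res(\xi_j)$.

\subsection{Panel trees and projectivities}\label{subsec:trees}

Call two rays to an ideal vertex $\xi$ equivalent if they share a subray. The classes form a locally finite metric tree $T_\xi$, the \textbf{panel tree}. Its vertices are the classes of rays lying in walls, and they have valency at least $3$. Its space of ends is canonically $\Res(\xi)$, which therefore has no isolated points.

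If $\eta$ is opposite $\xi$, we denote by $X(\eta,\xi)$ the union of the lines from $\eta$ to $\xi$. Every ray to $\xi$ ends in such a line. Hence
\[
X(\eta,\xi)\cong T_\xi\times\R\cong T_\eta\times\R .
\]
The resulting isometry $T_\eta\to T_\xi$ is a \textbf{perspectivity}. On ends, it matches the first and last chambers of each path of length $n$ from $\eta$ to $\xi$. A composite of perspectivities is a \textbf{projectivity}. Two ideal vertices of the same type have a common opposite, so they are related by a projectivity. We need the following result of Knarr \cite{Knarr}; see also \cite[Section~1.5]{VMbook}.
\begin{quote}
\emph{In a thick generalized $n$-gon with $n\ge3$, the group of projectivities from a vertex $\xi$ to itself is doubly transitive on $\Res(\xi)$.}
\end{quote}

Let $e$ be an edge of a wall $\ell$ from $\eta$ to $\xi$. All alcoves containing $e$ lie in $X(\eta,\xi)$, and they correspond bijectively to the edges of $T_\xi$ at the vertex $\ell$. For two edges of $\ell$, the resulting bijection between their alcoves is the combinatorial projection. This has the following consequence.
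\begin{itemize}
\item[$(*)$] If an automorphism fixes a segment of a wall pointwise, and fixes all alcoves on one edge of that segment, then it fixes all alcoves on each edge of that segment.
\end{itemize}

We shall repeatedly take limits along a wall $\ell$ from $\eta$ to $\xi$. Parametrize $\ell$ by arc length, with $\ell(0)$ a vertex, and let $\tau_t$ be the translation of $X(\eta,\xi)$ by $t$ towards $\xi$. Suppose that the oriented edges of $\ell$ starting at $\ell(0)$ and $\ell(t)$ have the same type. Then $\tau_t$ preserves the simplicial structure and the types, because $W$ contains the reflection in each of its walls. We call such a number $t$ a \textbf{period}.

\begin{lemma}\label{lem:limit}
Let $t_k\to\infty$ be periods and let $g_k\in G$ be such that $g_k\ell(t_k)$ stays bounded. After passing to a subsequence, the following hold.
\begin{enumerate}
\item On each bounded set, $g_k\tau_{t_k}$ eventually coincides with an isomorphism $\varphi$ of $X(\eta,\xi)$ onto a set $X(\eta',\xi')$.
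\item Let $\eta_1$ be opposite $\xi$, and let the projectivity $\eta_1\to\xi\to\eta$ send $C_1\in\Res(\eta_1)$ to $C\in\Res(\eta)$. Then $g_kC_1\to\varphi(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Local finiteness gives a limiting simplicial isometric embedding $\varphi$. It sends lines parallel to $\ell$ to lines parallel to $\varphi(\ell)$, and so induces an embedding of panel trees. For each edge $e$ of a wall parallel to $\ell$, it maps the alcoves on $e$ onto the alcoves on $\varphi(e)$. The embedding of trees is thus locally surjective, hence surjective.

The sets $X(\eta_1,\xi)$ and $X(\eta,\xi)$ coincide in a ball about $\ell(t)$ whose radius tends to infinity with $t$. The sectors $Q(\ell(t),C_1)$ and $Q(\ell(t),C)$ lie in these two sets, over the same ray of $T_\xi$. So they agree to a depth which tends to infinity, and the second claim follows.
\end{proof}

Since $G$ is cocompact, sequences $t_k$ and $g_k$ as in the lemma exist for every wall.

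\section{Density of periodic walls}\label{sec:periodic}

\begin{definition}
A wall is \textbf{periodic} if some element of $G$ translates it non-trivially along itself. We say that \textbf{periodic walls are dense} if every compact segment of a wall is contained in a periodic wall.
\end{definition}

\begin{proposition}\label{prop:periodic}
Periodic walls are dense if and only if $G$ fixes no ideal vertex. Both conditions hold if $G$ is unimodular.
\end{proposition}

\begin{proof}
For oriented edges of $X$, write $e\to e'$ if $e$ followed by $e'$ is a geodesic. Call $e$ \textbf{terminal} if, from every edge which can be reached from $e$ along arrows, one can reach a $G$-translate of $e$. Successors of terminal edges are terminal. As there are finitely many orbits of edges, a terminal edge can be reached from every edge.

If all edges are terminal, then periodic walls are dense. Indeed, any path $e_1\to\dots\to e_m$ then extends to a path from $e_1$ to some $ge_1$. The translates of the extended path under $\langle g\rangle$ form a local geodesic, hence a periodic wall.

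Suppose that $G$ is unimodular, with Haar measure $\mu$. Consider the Markov chain which moves from an edge to a uniformly chosen successor. In the link of a vertex of $X$, two opposite vertices have the same number of opposites. The transition matrix is therefore doubly stochastic. By the mass transport principle \cite{BLPS}, the weights $1/\mu(G_e)$ are stationary for the induced chain on the finite set of $G$-orbits. A finite chain with a positive stationary measure has no transient state. So all edges are terminal, and periodic walls are dense.

Suppose next that $G$ fixes an ideal vertex $\eta$, and let $b$ be a Busemann function at $\eta$. Then $b\circ g-b$ is constant for each $g\in G$. Being convex, $b$ is affine on every periodic wall. By thickness, an edge pointing to $\eta$ has a successor which does not point to $\eta$. On the union of these two edges $b$ is not affine, so periodic walls are not dense.

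Suppose finally that $G$ fixes no ideal vertex. Fix a type of ideal vertices. Among the ideal vertices to which a given edge $e$ points, those for which the ray starting with $e$ contains a terminal edge form a dense open set. By Baire's theorem there is an ideal vertex $\xi$ of the given type such that every wall ending at $\xi$ eventually consists of terminal edges. Apply Lemma~\ref{lem:limit} to one of these walls. Every edge of every wall from $\eta'$ to $\xi'$ is then terminal. Since each ray to $\eta'$ ends in $X(\eta',\xi')$, every edge pointing away from $\eta'$ is terminal.

The ideal vertices with this last property form a closed $G$-invariant set, and we have just seen that it contains vertices of both types. By Lemma~\ref{lem:minimal} below, it contains all ideal vertices. Every edge points away from some ideal vertex, so all edges are terminal.
\end{proof}

The next two lemmas complete the proof. They are not needed for unimodular groups. We say that a chamber $\{\eta_1,a_1\}$ \textbf{leads from $\eta_1$ to $\eta$} if $d(a_1,\eta)<d(\eta_1,\eta)<n$.

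\begin{lemma}\label{lem:polygon}
Let $\eta\neq\eta_1$ be ideal vertices of the same type, and let $C_1\in\Res(\eta_1)$ be a chamber which does not lead from $\eta_1$ to $\eta$. For every $C\in\Res(\eta)$, with at most one exception, there is a common opposite $\xi$ of $\eta$ and $\eta_1$ such that the projectivity $\eta_1\to\xi\to\eta$ sends $C_1$ to $C$.
\end{lemma}

\begin{proof}
Write $C_1=\{\eta_1,a_1\}$ and $C=\{\eta,a\}$. It suffices to find a vertex $\zeta$ joined to $\eta$ and $\eta_1$ by geodesics of length $n-1$ which pass through $a$ and $a_1$ respectively. Any neighbor $\xi$ of $\zeta$ off these two geodesics is then as required.

If $d(\eta,\eta_1)=2$, let $m$ be the common neighbor. We have $a_1\ne m$, and we assume $a\neq m$. The path $a,\eta,m,\eta_1,a_1$ has length at most $n+1$, so it lies in a $2n$-cycle. Take for $\zeta$ the vertex of this cycle opposite $m$.

Otherwise $n\in\{4,6\}$ and $d(\eta,\eta_1)\in\{n-2,n\}$, so that $d(a_1,\eta)=n-1$. All neighbors $a$ of $\eta$ but one are opposite $a_1$. For these, choose a geodesic from $a$ to $a_1$ which avoids $\eta$ and $\eta_1$. Take for $\zeta$ its midpoint if $n=4$, and a third neighbor of its midpoint if $n=6$.
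\end{proof}

\begin{lemma}\label{lem:minimal}
If $G$ fixes no ideal vertex, then every $G$-orbit in $\Ch$ is dense.
\end{lemma}

\begin{proof}
Let $Z\subset\Ch$ be a minimal non-empty closed invariant set, and let $D=\{\eta,a\}\in Z$. We first claim that, for some $g\in G$ with $g\eta\ne\eta$, the chamber $gD$ does not lead from $g\eta$ to $\eta$.

Suppose not. Whenever $g\eta\neq\eta$, there is then a unique geodesic from $\eta$ to $g\eta$, and it passes through $a$ and $ga$. So $d(a,ga)=d(\eta,g\eta)-2$. Since such elements $g$ exist, this description of $a$ also shows that $G_\eta$ fixes $a$. If $n\le4$, it follows that $G$ fixes $a$. If $n=6$, the orbit $Ga$ has diameter at most $2$, so it is a single vertex or has a unique common neighbor. In each case $G$ fixes an ideal vertex. This proves the claim.

Fix a type $i$ and a number $r>0$. Consider the pairs $(\eta,w)$, where $\eta$ is a vertex of type $i$ of a chamber of $Z$ and $w$ is a vertex of $T_\eta$. The \emph{defect} of such a pair is the number of points of $T_\eta$ at distance $r$ from $w$ which lie on no ray from $w$ to $Z\cap\Res(\eta)$. Choose a pair of least defect, and suppose that its defect is positive. The ends behind one of the missed points form an infinite subset of $\Res(\eta)$. By the claim and Lemma~\ref{lem:polygon}, one of these ends, $C$, is the image of some $C_1\in Z$ under a projectivity $\eta_1\to\xi\to\eta$. Apply Lemma~\ref{lem:limit} to the wall $w$ from $\eta$ to $\xi$. Then $Z\cap\Res(\eta')$ contains both $\varphi(Z\cap\Res(\eta))$ and $\varphi(C)$. So $(\eta',\varphi(w))$ has smaller defect, which is absurd.

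Hence for each $r$ there is a pair $(\eta_r,w_r)$ of defect $0$. We translate these pairs by elements of $G$ and let $r\to\infty$ along a subsequence. We may then assume that $w_r$ is the class of $[p,\eta_r)$ for a fixed vertex $p$, and that $\eta_r\to\eta$. At $p$, every chamber of $\Res(\eta_r)$ agrees to depth $r$ with a chamber of $Z$. By the remark after Lemma~\ref{lem:perturb}, $\Res(\eta)\subset Z$.

By the same remark, the vertices of type $i$ whose residue lies in $Z$ form a closed invariant set. By minimality, it contains the vertex of type $i$ of every chamber of $Z$. This holds for both types, and $\Delta$ is connected. Therefore $Z=\Ch$.
\end{proof}

\section{Non-discreteness as a source of transitivity}\label{sec:main}

\emph{In this section we assume that periodic walls are dense.}

\subsection{Invariance under projectivities}

\begin{definition}
Let $\xi$ be an ideal vertex and $w$ a vertex of $T_\xi$. We denote by $K(\xi,w)$ the group of isometries of $T_\xi$ induced by the elements of $G$ which fix pointwise some ray in the class $w$. We denote by $E(\xi)$ the group generated by the $K(\xi,w)$ as $w$ varies.

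We call $\xi$ \textbf{recurrent} if, for every parametrized wall $\ell$ ending at $\xi$ and every $N$, there are $g\in G$ and $t\ge N$ with $g\ell(s+t)=\ell(s)$ for $|s|\le N$.
\end{definition}

\begin{lemma}\label{lem:dense}
Recurrent vertices are dense among the ideal vertices of each type.
\end{lemma}

\begin{proof}
Let $\sigma=[p,q]$ be an oriented wall segment between two vertices. Let $\Omega_\sigma$ be the open and closed set of ideal vertices $\xi$ with $\sigma\subset[p,\xi)$. Let $\Omega_{\sigma,N}$ be the open subset where $[p,\xi)$ contains a $G$-translate of $\sigma$, with the same orientation, starting at distance at least $N$ from $p$.

If $\xi\in\Omega_\sigma$, every initial segment of $[p,\xi)$ lies in a periodic wall. When this segment is long, the forward end of the wall is close to $\xi$ and belongs to $\Omega_{\sigma,N}$. Thus $\Omega_\sigma\setminus\Omega_{\sigma,N}$ is nowhere dense. A vertex which avoids these countably many sets is recurrent, and Baire's theorem applies.
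\end{proof}

\begin{lemma}\label{lem:levi}
Let $\xi$ be recurrent, and let $\ell$ be any wall ending at $\xi$, with class $w\in T_\xi$. Then $K(\xi,w)$ is the group induced on $T_\xi$ by the pointwise fixator of $\ell$ in $G$. In particular, it is compact.
\end{lemma}

\begin{proof}
Let $L\le K(\xi,w)$ be the compact group induced by the fixator of $\ell$, and let $\eta$ be the other end of $\ell$. Choose $g_k$ and $t_k\geq k$ with $g_k\ell(s+t_k)=\ell(s)$ for $|s|\le k$. The limit $\varphi$ given by Lemma~\ref{lem:limit} fixes $\ell$ pointwise. So it acts on $X(\eta,\xi)=T_\xi\times\R$ as $f\times\mathrm{id}$, where $f$ is an isometry of $T_\xi$ fixing $w$.

Let $x\in G$ fix a ray in the class $w$, and let $\bar x$ be the isometry of $T_\xi$ which it induces. As $x$ preserves the Busemann functions at $\xi$, for each $z\in T_\xi\times\R$ we have
\[
x\tau_t z=\tau_t(\bar x\times\mathrm{id})z\qquad\text{for all large }t.
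\]
The elements $g_kxg_k^{-1}$ fix segments which exhaust $\ell$. A subsequence converges to some $y\in G$ fixing $\ell$, and the displayed formula gives $y\varphi=\varphi\circ(\bar x\times\mathrm{id})$. Thus $y$ induces $f\bar xf^{-1}$, and we obtain
\[
fLf^{-1}\le fK(\xi,w)f^{-1}\le L .
\]
The compact groups $fLf^{-1}$ and $L$ induce finite groups of the same order on each ball about $w$. Hence they are equal, and $K(\xi,w)=L$.
\end{proof}

\begin{theorem}[Invariance Theorem]\label{thm:invariance}
Let $\xi$ be a recurrent ideal vertex.
\begin{enumerate}
\item For every $\eta$ opposite $\xi$, the perspectivity $T_\xi\to T_\eta$ conjugates $E(\xi)$ into $E(\eta)$.
\item For every recurrent $\xi'$, every projectivity $T_\xi\to T_{\xi'}$ conjugates $E(\xi)$ onto $E(\xi')$.
\end{enumerate}
\end{theorem}

\begin{proof}
The fixator of a wall from $\eta$ to $\xi$ commutes with the perspectivity $h\colon T_\xi\to T_\eta$. So Lemma~\ref{lem:levi} gives $hK(\xi,w)h^{-1}\le K(\eta,hw)$. This proves the first claim. If $\eta$ is recurrent too, equality holds by symmetry.

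Now let $h$ be the projectivity along a chain $\xi=\xi_0,\xi_1,\dots,\xi_m=\xi'$ of successively opposite vertices. For each $w\in T_\xi$, the point $hw$ is unchanged by a small perturbation of $\xi_1,\dots,\xi_{m-1}$. To see this, let $\ell_j$ be the line from $\xi_{j-1}$ to $\xi_j$ which represents the image of $w$ at that stage. Choose $p_0\in\ell_1$, $p_m\in\ell_m$, and $p_j\in\ell_j\cap\ell_{j+1}$ for $0<j<m$. By Lemma~\ref{lem:perturb}, after a small perturbation there is still a line from $\xi_{j-1}$ to $\xi_j$ through $p_{j-1}$ and $p_j$. The image of $w$ is therefore still the class of $[p_m,\xi')$.

By Lemma~\ref{lem:dense}, there are thus projectivities $h_k\colon T_\xi\to T_{\xi'}$ along chains of recurrent vertices such that, for each $w$, eventually $h_kw=hw$. For large $k$ we then have $h_kK(\xi,w)h_k^{-1}=K(\xi',hw)$. These groups are compact, so the equality passes to the limit $h$.
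\end{proof}

\begin{corollary}\label{cor:dichotomy}
Suppose that $E(\xi)\neq1$ for some recurrent $\xi$. Then $G_\eta$ is transitive on $\Res(\eta)$ for every ideal vertex $\eta$ of the same type as $\xi$. If $n=3$, this holds for both types.
\end{corollary}

\begin{proof}
The orbits of $E(\xi)$ on $\Res(\xi)$ are permuted by the projectivity group, which is doubly transitive. They are not all singletons, so $E(\xi)$ is transitive. By the second part of Theorem~\ref{thm:invariance}, the same is true of all recurrent vertices of this type. Every vertex $\eta$ of the opposite type is opposite one of them, because opposition is open. By the first part, $E(\eta)$ is transitive.

If $n$ is even, opposite vertices have the same type. If $n=3$ they have different types, and we apply the argument a second time.
\end{proof}

\subsection{Consequences of non-discreteness}

\begin{theorem}\label{thm:nontrivial}
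If $G$ is not discrete, then $E(\xi)\ne1$ for some recurrent ideal vertex $\xi$.
\end{theorem}

We split the proof into several lemmas. Call a linear form $\theta$ of norm $1$ on $\A$ \textbf{transverse} if its kernel is a wall and it is positive on $Q_0\setminus\{0\}$. A \textbf{level} of $\theta$ is a number $R$ such that $\{\theta=R\}$ is a wall. Let $Q=\iota(Q_0)$ be a sector and $R>0$ a level. We call $\iota(Q_0\cap\{\theta=R\})$ the \textbf{$R$-side} of $Q$. It is a union of edges, and it joins the two boundary rays of $Q$. An automorphism \textbf{branches} along a wall segment if it fixes the segment pointwise and moves an alcove on one of its edges. By $(*)$ it then moves an alcove on each of them.

\begin{lemma}\label{lem:side}
Suppose that $G$ is not discrete. There are a transverse form $\theta$, a vertex $v$ of the type of $0$, and an alcove $c$ at $v$, with the following property. For arbitrarily large levels $R$, some $x_R\in G$ fixes pointwise the $R$-side of every sector with tip $v$ and germ $c$, and branches along one of these $R$-sides.
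\end{lemma}

\begin{proof}
Fix a vertex $o$ of the type of $0$, and let $x\in G\setminus\{1\}$ fix a ball of large radius $r$ about $o$. Put
\[
\Pi=\{y\in\A\colon x\iota(y)=\iota(y)\text{ for every chart }\iota\text{ with }\iota(0)=o\}.
\]
This is a $W_0$-invariant convex subcomplex of $\A$ containing the disc of radius $r$ about $0$. It is not all of $\A$, so it is bounded, since $W_0$ is irreducible. Thus $\Pi$ is a convex polygon with at most $2n$ sides, each lying in a wall.

Hence some side meets $Q_0$ in a segment $J$ whose length tends to infinity with $r$. By invariance of $\Pi$, the outer unit normal of any side meeting the interior of $Q_0$ belongs to $Q_0$. As the angle of $Q_0$ is acute, the scalar product with such a normal is a transverse form. Let $\theta$ be the form obtained from $J$, and let $m$ be its value on $J$. An alcove beyond an edge of $J$ is not in $\Pi$. So there is a chart $\iota$ with $\iota(0)=o$ such that $x$ branches along $\iota(J)$.

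We have $J=(u_0+Q_0)\cap\{\theta=m\}$ for some $u_0\in Q_0$. Choose $u\in u_0+Q_0$ in the translation lattice of $W$, within a distance of $u_0$ which depends only on $W$. Put $v=\iota(u)$ and $R=m-\theta(u)$, and let $c$ be the germ of $\iota(u+Q_0)$. Then $R$ is a level which tends to infinity with $r$, and $x$ branches along the $R$-side of $\iota(u+Q_0)$. By Lemma~\ref{lem:glue}, every sector with tip $v$ and germ $c$ has the form $\iota'(u+Q_0)$ with $\iota'(0)=o$. Its $R$-side lies in $\iota'(J)$, and so is fixed by $x$.

There are finitely many transverse forms, and finitely many $G$-orbits of pairs $(v,c)$. Letting $r\to\infty$, passing to a subsequence and conjugating, we can make $\theta$, $v$ and $c$ independent of $r$.
\end{proof}

The next lemma spreads the branching from one direction to an open set of directions which does not depend on $R$.

\begin{lemma}\label{lem:open}
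In the situation of Lemma~\ref{lem:side}, there is a non-empty open set $O\subset\Ch$ such that, for arbitrarily large levels $R$, the element $x_R$ branches along the $R$-side of $Q(v,C)$ for every $C\in O$.
\end{lemma}

\begin{proof}
Let $\delta$ be the diameter of an alcove. Write $C\approx C'$ if the chambers $C$ and $C'$ share a vertex and their sectors at $v$ agree to depth $2\delta$. Let $\sim$ be the equivalence relation generated by $\approx$. Equivalent chambers have the same germ at $v$.

Suppose that $C\approx C'$, with common vertex $\xi$. The intersection of the two sectors is closed and convex, and contains $[v,\xi)$. Since $2\delta\sin(\pi/n)\ge\delta$, it contains every point of either sector within distance $\delta$ of this ray. So the two $R$-sides have an edge in common, for every level $R>0$. Suppose moreover that the common germ is $c$. By $(*)$, the element $x_R$ then branches along both $R$-sides or along neither. Hence it branches along the $R$-sides of all chambers in some class of $\sim$.

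We claim that these classes are open. Let $C\in\Ch$. As residues have no isolated points, there is a gallery
\[
C=C_0\approx C_1\approx\dots\approx C_n
\]
in which consecutive chambers are distinct and the types of the shared vertices alternate. Then $C_n$ is opposite $C_0$, and the gallery lies in the boundary of an apartment. Let $C'$ be close to $C$. By Lemma~\ref{lem:perturb}, there is a gallery $C'=C'_0,\dots,C'_n=C_n$ with each $C'_j$ close to $C_j$. If $C'$ is close enough, the sectors at $v$ of all these chambers agree to depth $2\delta$. Therefore $C'\sim C_n\sim C$, which proves the claim.

Since $\Ch$ is compact, there are finitely many classes. One of them serves for arbitrarily large $R$.
\end{proof}

\begin{lemma}\label{lem:patch}
Let $\iota$ be a chart, let $B\subset\A$ be a bounded set containing an alcove, and let $\rho$ be a boundary ray of $Q_0$. There are arbitrarily long vectors $\tau\in\rho$ for which one can find a chart $\iota'$ and $g\in G$ with
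\[
\iota'(y)=\iota(y)\quad\text{and}\quad\iota'(y+\tau)=g\iota(y)\qquad\text{for all }y\in B.
\]
The translation by any such $\tau$ belongs to $W$.
\end{lemma}

\begin{proof}
We may assume that $B$ is a disc about $0$. Let $\ell$ be a periodic wall which contains a long segment of $\iota(\R\rho)$ centered at $\iota(0)$. Its ends $\eta,\xi$ are close to those of $\iota(\R\rho)$. By Lemma~\ref{lem:perturb}, some chart $\iota'$ coincides with $\iota$ on $B$ and maps $\R\rho$ onto $\ell$. Its image lies in $X(\eta,\xi)=T_\xi\times\R$.

An element of $G$ which translates $\ell$ acts on this product by a translation of $\R$ and an isometry of $T_\xi$ fixing a vertex. As $T_\xi$ is locally finite, some power of it fixes pointwise the projection of $\iota(B)$ to $T_\xi$. Further powers, of the appropriate sign, give $g$ and $\tau$. The last claim holds because $g$ preserves types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nontrivial}]
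Suppose that $G$ is not discrete and that $E(\xi)=1$ for all recurrent $\xi$. Call a wall segment \textbf{rigid} if no element of $G$ branches along it. Translates of rigid segments by $G$ are rigid, and so are wall segments containing a rigid one.

Every wall $\ell$ with a recurrent end contains a rigid segment. Indeed, the fixator of $\ell$ acts trivially on the panel tree, so it lies in the open subgroup fixing all alcoves on a given edge of $\ell$. By compactness, the same is true of the fixator of a sufficiently long segment.

Take $\theta$, $v$ and $O$ from Lemmas~\ref{lem:side} and~\ref{lem:open}. Choose a chart $\iota_0$ with $\iota_0(0)=v$, and a number $k$ larger than the diameter of an alcove, such that all sectors in
\[
\mathcal S=\{Q\colon Q\text{ has tip }v\text{ and agrees with }\iota_0(Q_0)\text{ to depth }k\}
\]
represent chambers of $O$. Let $\mathcal R$ be the set of levels $R>0$ for which some sector in $\mathcal S$ has a rigid $R$-side. We shall show that $\mathcal R$ contains all large levels. This contradicts Lemma~\ref{lem:open}.

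Let $B_0$ be the disc of radius $k$ about $0$. Apply Lemma~\ref{lem:patch} to $\iota_0$ and $B_0$, obtaining $\iota'$, $g$ and $\tau$, and put $\lambda=\theta(\tau)>0$. If $Q\in\mathcal S$, then $gQ$ agrees with $\iota'(\tau+Q_0)$ to depth $k$. By Lemma~\ref{lem:glue}, $gQ=\iota''(\tau+Q_0)$ for a chart $\iota''$ with $\iota''(Q_0)\in\mathcal S$. The $(R+\lambda)$-side of $\iota''(Q_0)$ contains the $R$-side of $gQ$. Therefore
\[
\mathcal R+\lambda\subset\mathcal R .
\]

It remains to find an interval of length $\lambda$ all of whose levels lie in $\mathcal R$. By Lemmas~\ref{lem:perturb} and~\ref{lem:dense}, there is a chart $\iota_1$ which coincides with $\iota_0$ on $B_0$ and sends one end of $\ker\theta$ to a recurrent vertex. Each of the finitely many walls $\iota_1(\{\theta=R\})$ with $0\le R\le\lambda$ contains a rigid segment. Choose a disc $B\supset B_0$ such that $\iota_1(B)$ contains all these segments.

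Apply Lemma~\ref{lem:patch} to $\iota_1$, $B$ and one boundary ray of $Q_0$, obtaining a vector $\tau_1$. Apply it again to the resulting chart, the set $B\cup(B+\tau_1)$ and the other boundary ray, obtaining $\tau_2$. Put $\sigma=\tau_1+\tau_2$. We get a chart $\iota_2$ and $h\in G$ with
\[
\iota_2(y)=\iota_1(y)\quad\text{and}\quad\iota_2(y+\sigma)=h\iota_1(y)\qquad\text{for all }y\in B.
\]
If $\tau_1$ and $\tau_2$ are chosen long enough, then $B+\sigma\subset Q_0$. The sector $\iota_2(Q_0)$ belongs to $\mathcal S$, and its $R$-side is rigid for every level $R\in[\theta(\sigma),\theta(\sigma)+\lambda]$. This completes the proof.
\end{proof}

\subsection{The Moufang property}

We shall use the following remark twice. Suppose that $G$ is transitive on $\Ch$, or on the ideal vertices of one type. Since $G$ is $\sigma$-compact, orbit maps are open, so the vertex stabilizers $G_p$ have open orbits on this compact space. There are finitely many $G$-orbits of vertices in $X$. Hence there is a constant $k$ with the following property.
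\begin{itemize}
\item[$(**)$] For every vertex $p$ of $X$, two points of this space whose sectors, or rays, at $p$ agree to depth $k$ lie in the same $G_p$-orbit.
\end{itemize}

\begin{proposition}\label{prop:transitive}
If $G$ is not discrete, then it is transitive on $\Ch$.
\end{proposition}

\begin{proof}
As $\Delta$ is connected, it suffices to show that $G_\eta$ is transitive on $\Res(\eta)$ for every ideal vertex $\eta$. By Theorem~\ref{thm:nontrivial} and Corollary~\ref{cor:dichotomy}, this holds if $n=3$, and it holds for one type, say type $1$, if $n\in\{4,6\}$. In the latter case $G$ is transitive on the vertices of type $2$, so these are all recurrent. By Corollary~\ref{cor:dichotomy}, it remains to exclude that $E(\xi)=1$ for all $\xi$ of type $2$. Assume that this is the case.

Choose two non-backtracking paths of length $n$ in $\Delta$,
\[
\xi,\ \eta_1,\ \xi_2,\ \eta_3',\ \dots,\ \xi'\qquad\text{and}\qquad \xi,\ \eta_1,\ \xi_2,\ \eta_3'',\ \dots,\ \xi'',
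\]
with $\xi$ of type $2$ and $\eta_3'\neq\eta_3''$. Both $\xi'$ and $\xi''$ are opposite $\xi$. There is a special vertex $p$ such that the ray $[p,\xi)$ lies in both $X(\xi',\xi)$ and $X(\xi'',\xi)$. For a vertex $q$ far out on this ray, $(**)$ gives an element of $G_q$ which sends $\xi'$ to $\xi''$. It fixes the common initial segment $[q,p]$ of the rays $[q,\xi')$ and $[q,\xi'')$.

Letting $q\to\xi$, we obtain in the limit an element $u\in G$ which fixes $[p,\xi)$ and sends $\xi'$ to $\xi''$. Since $E(\xi)=1$, it fixes $\eta_1$. It therefore maps the first path to the second, so it fixes $\xi_2$ and moves $\eta_3'$. It also fixes the ray $[p,\xi_2)$, which lies in a wall because $p$ is special. This contradicts $E(\xi_2)=1$.
\end{proof}

A \textbf{root} of $\Delta$ is a non-backtracking path $(x_0,\dots,x_n)$. Its \textbf{root group} consists of the automorphisms of $\Delta$ which are trivial on $\Res(x_i)$ for $0<i<n$. This group acts freely on the set of apartments of $\Delta$ containing the root, and $\Delta$ is \textbf{Moufang} if this action is always transitive. The following result is essentially due to Caprace and Monod \cite{CM}.

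\begin{proposition}\label{prop:moufang}
If $G$ is transitive on $\Ch$, then $\Delta$ is Moufang and $G$ contains its root groups.
\end{proposition}

\begin{proof}
Let $F$ and $F'$ be apartments of $X$ which meet in a half-plane $H$. We first show that the isomorphism $F\to F'$ fixing $H$ is induced by some $u\in G$. Let $C$ be a chamber in the boundary of $H$, and let $D$ and $D'$ be its opposites in $F$ and $F'$. Let $p_j$ be special vertices tending to infinity along a ray in $H$ which points to the interior of $C$. By $(**)$, for large $j$ some element of $G_{p_j}$ maps $Q(p_j,D)$ onto $Q(p_j,D')$. These sectors exhaust $F$ and $F'$, and we take for $u$ a limit of these elements.

Every wall of $F$ bounds a third half-plane. A product of three elements as above therefore stabilizes $F$ and induces the reflection in that wall. So the stabilizer of $F$ in $G$ induces all of $W$.

Let $(x_0,\dots,x_n)$ be the root bounding $H$, and let $0<i<n$. Choose $a\in G$ which translates $F$ towards $x_i$. It fixes a vertex of $T_{x_i}$, so $a^{k_j}$ tends to the identity on $T_{x_i}$ for some sequence $k_j\to\infty$. The half-planes $a^{-k_j}H$ exhaust $F$. Hence a subsequence of $a^{-k_j}ua^{k_j}$ converges to an element $l\in G$ which fixes $F$ pointwise and acts on $\Res(x_i)$ as $u$ does. If $u$ is trivial on some $\Res(x_m)$, then so is $l$.

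Thus $ul^{-1}$ still fixes $H$ and maps $F$ to $F'$. It is trivial on $\Res(x_i)$, and on each $\Res(x_m)$ on which $u$ was trivial. Doing this for $i=1,\dots,n-1$ in turn produces an element of $G$ which lies in the root group and maps $F$ to $F'$. Any two distinct apartments of $\Delta$ containing a common root bound such a pair $F,F'$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~A]
If $G$ fixes an ideal vertex, then it is not unimodular by Proposition~\ref{prop:periodic}, and (ii) holds. Otherwise periodic walls are dense, by the same proposition. If $G$ is then not discrete, Propositions~\ref{prop:transitive} and~\ref{prop:moufang} give (iii).

The three cases exclude one another. Indeed, discrete groups are unimodular, while the group generated by the root groups is non-discrete and transitive on $\Ch$.
\end{proof}

\section{Applications to simple groups and to lattices}\label{sec:appl}

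\subsection{Flat rank}

We use the following results. Finitely generated abelian subgroups are flat \cite{W04}. Suppose that a closed automorphism group of $X$ is transitive on the pairs of alcoves at each Weyl distance. Then its flat rank is at most $2$, and an element $g$ fixes a point of $X$ exactly when $g$ and $g^{-1}$ both have scale $1$ \cite[Theorem~A and Section~2.2]{BRW}.

\begin{proof}[Proof of Theorem~B]
By Theorem~A, $X$ is a Bruhat--Tits building and $G$ contains the group $G^\dagger$ generated by the root groups. By the classification of locally finite Bruhat--Tits buildings \cite[Chapter~28]{Weiss}, $G^\dagger$ has the form $\mathbf G(k)^+/Z$. It is closed and normal in $\Aut(X)$, and it acts strongly transitively.

Strong transitivity gives $\frk(G)\le2$. A maximal split torus provides a subgroup $\mathbb Z^2\le G^\dagger$ whose non-trivial elements fix no point of $X$. This subgroup is flat of rank $2$, so $\frk(G)=2$. If $G$ is topologically simple, it equals its closed normal subgroup $G^\dagger$.
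\end{proof}

A non-compact, topologically simple group has no non-trivial compact normal subgroup, and no non-trivial finite or abelian Hausdorff quotient. So Theorem~B applies to every non-discrete, topologically simple, locally compact group which acts continuously, properly and cocompactly on $X$.

\subsection{Rigidity of exotic lattices}

We need the quasi-isometric rigidity of Euclidean buildings, due to Kleiner and Leeb \cite{KL} and, without a Moufang assumption, to Kramer and Weiss \cite{KW}. For a cocompact building $X$ as in Theorem~A it reads as follows. \emph{Every quasi-isometry of $X$ lies at bounded distance from a unique automorphism, and the bound depends only on $X$ and the quasi-isometry constants.}

\begin{proof}[Proof of Theorem~C]
By \cite{Tits}, $X$ has dimension $2$. The group $\Aut(X)$ contains a lattice, so it is unimodular. The same is true of its type-preserving subgroup, which is open of finite index. As $X$ is exotic, Theorem~A shows that this subgroup is discrete. Hence $\Aut(X)$ is discrete, and the lattice $\Gamma$, which acts cocompactly on $X$, has finite index in it.

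Let $\Lambda$ be a finitely generated group quasi-isometric to $\Gamma$, hence to $X$. Its left translations define quasi-isometries of $X$ with uniform constants. Replacing each by the automorphism close to it gives a homomorphism $\Lambda\to\Aut(X)$. By uniformity, the resulting action is proper and cocompact. Its kernel is therefore finite, and its image has finite index in the discrete group $\Aut(X)$.
\end{proof}

Here, as throughout the paper, a uniform lattice means a discrete subgroup of $\Aut(X)$ which acts cocompactly on $X$.

\end{document}
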